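\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem*{MAIN}{Main Theorem}
\theoremstyle{definition}
\newtheorem{DEF}[THM]{Definition}
\newtheorem{NOT}[THM]{Notation}
\newtheorem{CONV}[THM]{Convention}
\newtheorem{RMK}[THM]{Remark}
\newtheorem{EXP}[THM]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
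\newcommand{\sL}{\mathsf L}
\newcommand{\sn}{\mathsf n}
\newcommand{\SF}{\mathit{SF}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Polarized Floer flow categories are Morse flow categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Floer homotopy types are built either from flow categories, following Cohen, Jones and Segal, or as Conley indices of finite-dimensional approximations. We carry out the second construction for every Lagrangian or Hamiltonian Floer problem with an isolated compact space of trajectories and vanishing polarization class. In the Morse-Smale case, we prove that translation of Floer trajectories is topologically conjugate to the gradient flow of an explicit function of finitely many variables, on an isolated invariant set. The Floer flow category is therefore isomorphic to a Morse flow category. It inherits smooth corner structures and stable normal framings for which the Cohen-Jones-Segal construction recovers the Conley index. No gluing theorem is used. Without transversality, we obtain genuinely equivariant Floer spectra for compact Lie group actions, and compute their geometric fixed points.
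\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Floer homotopy theory aims to exhibit a given Floer homology as the homology of a spectrum. Two methods for doing so are in common use.
\begin{itemize}
\item[\sc i.] The method of Cohen, Jones and Segal \cite{CJS} (CJS for short) starts from the \emph{flow category}, whose morphism spaces are the compactified moduli spaces of trajectories of all dimensions. It needs smooth corner structures on these spaces and coherent stable framings. In symplectic topology such data have been produced from gluing estimates and index theory by Large \cite{Large}; see also \cite{PS,AB}.
\item[\sc ii.] \emph{Finite-dimensional approximation} replaces the equation by a flow on a finite-dimensional space and takes a Conley index. It goes back to Conley and Zehnder \cite{CZ}, and underlies Manolescu's Seiberg-Witten spectrum \cite{Man}. It needs neither transversality nor gluing, and it respects group actions.
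\end{itemize}
The second method has relied on special features of the problem. It is available for semilinear equations on a Hilbert space \cite{GIP,Man}, and for cotangent bundles by work of Kragh \cite{Kragh}; Floer's early paper \cite{Fl86} also applies Conley theory to certain K\"ahler manifolds. We know of no such construction for a general Liouville or aspherical manifold. Moreover, the direct comparisons with the original equation that we know of are homological, as in Milinkovi\'c-Oh \cite{MO} for generating functions and Lidman-Manolescu \cite{LM} for monopoles. For cotangent bundles, the spectra on the two sides have been studied separately through the free loop space \cite{Kragh,Blakey}. Hedenlund and Oldervoll \cite{HO} point out, in the Seiberg-Witten context, that a direct relation between the two methods is missing from the literature.

In finite dimensions the situation is understood. Bonciocat \cite{Bon} constructs corner structures and stable normal framings for Morse-Bott flow categories, and proves that the CJS construction returns the stable homotopy type of the manifold; see also \cite{CK}. Morse theory serves there as a test case for Floer theory. The aim of the present paper is to show that, under the hypothesis of Cohen, Jones and Segal, symplectic Floer theory \emph{is} an instance of this test case.

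We work with an \emph{isolated set} $\cS$ of Floer trajectories (Def.~\ref{def:iso}). The main examples are the set of all finite-energy strips between two compact exact Lagrangians in a Liouville manifold, and the set of all contractible finite-energy cylinders of a Hamiltonian on a closed symplectically aspherical manifold. Such a set has a \emph{polarization class}, a map to $U/O$, whose vanishing is the condition proposed in \cite{CJS} for the existence of a framing. When it vanishes we choose a \emph{normal polarization} (Def.~\ref{def:np}), which plays the role of the stable normal framing in \cite{Bon}.

\begin{MAIN}
Let $\cS$ be an isolated set of Floer trajectories with vanishing polarization class, and fix a normal polarization. For all large $N$ there is an explicit function $f_N$ on an open subset of a finite-dimensional vector space, and an isolated invariant set $S_N$ of its negative gradient flow, with the following properties.
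\begin{itemize}
\item[\sc i.] If $\cS$ is Morse-Smale, then so is $S_N$, and there is a homeomorphism $\cS\to S_N$ which conjugates translation to the gradient flow. In particular, the Floer flow category is isomorphic, as a topological category, to the Morse flow category of $f_N$ on $S_N$. {\sc(Thms.~\ref{thm:flat} \& \ref{thm:conj})}
\item[\sc ii.] In that case the Floer flow category carries smooth corner structures and a stable normal framing whose CJS construction is the suitably desuspended Conley index $\SF(\cS)$ of $S_N$. {\sc(Thm.~\ref{thm:cjs})}
\item[\sc iii.] Without any non-degeneracy or transversality, $\SF(\cS)$ is independent of $N$ and invariant under continuation. If a compact Lie group $\Gamma$ preserves the data, then $\SF(\cS)$ is a genuine $\Gamma$-spectrum, and its geometric fixed points under a closed subgroup $\Gamma'$ are $\SF(\cS^{\Gamma'})$. {\sc(Thm.~\ref{thm:sf})}
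\end{itemize}
\end{MAIN}

Part {\sc i} identifies the compactified moduli spaces of all dimensions at once, compatibly with breaking. Some hypothesis is needed for this, since Morse flow categories are graded and framed. Part {\sc ii} gives a construction of a framed Floer flow category which involves no gluing analysis. As for part {\sc iii}, the closest earlier spectra are the circle-equivariant ones of C\^ot\'e-Kartal \cite{CK} and the cyclotomic ones of Rezchikov \cite{Rez}, both for Hamiltonian Floer theory and both built from flow categories. Homological localization theorems for groups of prime order are due to Seidel-Smith \cite{SS}, Large \cite{Large2} and Bao-Lawson-Mak \cite{BLM}.

The proof has three steps. First, we embed the symplectic manifold in a twisted cotangent bundle of an open set in a vector space, and use the polarization to add a strongly hyperbolic Hamiltonian in the normal directions. This creates no new trajectories. Embedding in a standard space and polarizing the normal bundle is an idea familiar from the sheaf-theoretic work of Nadler-Shende \cite{NS}. Second, we observe that the symbol of the resulting quasilinear equation is \emph{triangular}, so that Fourier truncation preserves the elliptic estimates. Third, we join the equation to its truncation and transport the solutions by Moser's trick, in a Banach space of \emph{bounded} trajectories. In this space the linearized operators have right inverses which stay bounded when trajectories break, and this is what replaces gluing. The last step is modelled on Robbin's proof of structural stability \cite{Robbin}.

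\begin{RMK}
The smooth structures and framings in part {\sc ii} are transported from finite dimensions. We do not prove that they agree with those obtained from gluing and index theory in \cite{Large,PS}; the underlying topological flow category is the same. Likewise, we treat the normal polarization, including its embedding, as part of the input. Trajectory spaces with bubbling are not considered.
\end{RMK}

\subsection{Organization and Conventions}
In \S\ref{sec:def} we give the definitions, including that of a \emph{flat problem}, a Floer-type equation on a vector space. In \S\ref{sec:flat} we turn a polarized Floer problem into a flat one. In \S\ref{sec:gal} we truncate flat problems and prove part {\sc iii}. Part {\sc i} is proved in \S\ref{sec:conj}, and part {\sc ii} in \S\ref{sec:cjs}.

Throughout, $I=[0,1]$ and $i\in\{0,1\}$. A dot denotes $\partial_s$ and a prime denotes $\partial_t$, for $(s,t)\in\R\times I$. We write $u(s)$ for the path $u(s,\cdot)$, and $\|\cdot\|$, $\|\cdot\|_\infty$ for the $L^2$ and supremum norms on $I$. We fix cut-off functions $\chi_n(s)=\chi_1(s/n)$, where $\chi_1$ has compact support and equals $1$ near $0$. Note that $\int\dot\chi_n^2\,ds=O(1/n)$.

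\section{Preliminaries of Floer theory and definitions}\label{sec:def}

In this section we describe the class of Floer problems to which our results apply, and the linear setting to which they will be reduced.

Let $(M,\omega)$ be a symplectic manifold with properly embedded Lagrangians $L_0,L_1$. Let $H_t$ be a Hamiltonian with vector field $X_t$, and let $J_t$ be compatible almost complex structures, for $t\in I$. On the space $\cP$ of $H^1$ paths from $L_0$ to $L_1$ there is the closed action form $\xi\mapsto\int\omega(\gamma'-X_t,\xi)\,dt$. A \emph{Floer trajectory} is a smooth map $u:\R\times I\to M$ with $u(s,i)\in L_i$ and
\[ \dot u+J_t(u'-X_t)=0. \]

\begin{DEF}\label{def:iso}
Let $\cS$ be a translation-invariant set of Floer trajectories which is compact in $C^\infty_\loc$, and put $S=\{u(0):u\in\cS\}\subset\cP$. We call $\cS$ \textbf{isolated} if $S$ has an open neighborhood $\cP_0$ such that the action form has a primitive $\cA_M$ on $\cP_0$, and every trajectory with $u(s)\in\cP_0$ for all $s$ belongs to $\cS$.

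We call $\cS$ \textbf{Morse-Smale} if its constant trajectories are non-degenerate chords, and the linearized Floer operator $W^{1,2}\to L^2$ is onto at every $u\in\cS$. Its \textbf{flow category} $\cF(\cS)$ then has the constant trajectories as objects, the broken trajectories as morphisms, and concatenation as composition.
\end{DEF}

The usual topology on broken trajectories is the Hausdorff topology on the closed subsets of $\cS$ which they sweep out. Thus $\cF(\cS)$ depends only on $\cS$ as a space with a flow. The same description applies to a Morse-Smale isolated invariant set of a finite-dimensional gradient flow. Recall also that along a trajectory with non-degenerate limits, bounded solutions of the adjoint linearized equation decay exponentially. So in the Morse-Smale case \emph{the adjoint equation has no non-zero bounded solution}, and this is the form in which we use the condition.

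\begin{EXP}\label{exp:iso}
By Gromov-Floer compactness, the set of all finite-energy trajectories is isolated if $L_0,L_1$ are compact exact Lagrangians in a Liouville manifold, with the usual conditions on $(H,J)$ at infinity. The same holds if $M,L_0,L_1$ are closed, $\omega$ vanishes on $\pi_2(M)$ and $\pi_2(M,L_i)$, and we restrict to a component of $\cP$ on which the action form is exact. Hamiltonian Floer theory is included: folding a cylinder $u$ to the strip $(u(s/2,t/2),u(s/2,1-t/2))$ identifies it with the Floer theory of the diagonal in $M\times\overline M$.
\end{EXP}

\begin{DEF}
A \emph{triple} over $S$ is a symplectic vector bundle over $S\times I$, with Lagrangian subbundles over $S\times\{0\}$ and $S\times\{1\}$. A \textbf{polarization} is a Lagrangian subbundle over $S\times I$ extending these two. A real bundle $\ell$ over $S\times I$ defines a triple $\ell_\C=(\ell\otimes\C;\ell,\ell)$, and a triple has a polarization if and only if it is isomorphic to some $\ell_\C$. The \emph{tangent triple} $\mathbf T$ is the pullback of $(TM;TL_0,TL_1)$ by evaluation. We say that $\cS$ is \textbf{stably polarizable} if $\mathbf T\oplus R_\C$ has a polarization for some vector space $R$.
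\end{DEF}

The difference of the two Lagrangian subbundles of $\mathbf T$ is the \emph{polarization class} $S\to U/O$. It is null-homotopic exactly when $\cS$ is stably polarizable. This holds in the setting of \cite{Large}, where $TM$ is stably a complexification $\ell\otimes\C$ and each $TL_i$ is stably homotopic to $\ell$. For Hamiltonian Floer theory the first of these two conditions suffices.

\begin{CONV}
In \S\S\ref{sec:def}--\ref{sec:gal} a compact Lie group $\Gamma$, possibly trivial, acts on $M$ and preserves $\omega,L_i,H,J,\cS,\cA_M$. All vector spaces are orthogonal representations, and all choices, including polarizations, are invariant. In \S\S\ref{sec:conj}--\ref{sec:cjs} the group is trivial.
\end{CONV}

\begin{NOT}
Given a Euclidean space $V$ with subspaces $V_0,V_1$, put $Y=V\times V$, with coordinates $(q,p)$. Put $J_0(q,p)=(-p,q)$, $\omega_0=\ip{J_0\cdot,\cdot}$ and $\Lambda_i=V_i\times V_i^\perp$. Let
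\[ E=L^2(I;Y),\qquad W=\{u\in H^1(I;Y):u(i)\in\Lambda_i\},\qquad \sL=J_0\partial_t:W\to E. \]
The operator $\sL$ is self-adjoint with compact resolvent, and $\|u\|_W^2=\|u\|^2+\|\sL u\|^2$. For an interval $\Delta\subseteq\R$ put
\[ \cE^0(\Delta)=L^2(\Delta;E),\qquad \cW^0(\Delta)=L^2(\Delta;W)\cap H^1(\Delta;E). \]
Let $\cE^1(\Delta)$ and $\cW^1(\Delta)$ consist of those $\xi$ for which both $\xi$ and $\dot\xi$ lie in $\cE^0(\Delta)$, respectively $\cW^0(\Delta)$. For compact $\Delta$, the space $\cW^1(\Delta)$ embeds in $C^0(\Delta;W)$, and embeds compactly in $\cE^0(\Delta)$. Finally, $\cE$ and $\cW$ are the Banach spaces of functions on $\R$ normed by the supremum of the $\cE^1(\Delta)$, respectively $\cW^1(\Delta)$, norms over all intervals $\Delta$ of length one. Their elements need not decay.
\end{NOT}

\begin{DEF}\label{def:flat}
Call a matrix function $\beta$ on $I$ \emph{magnetic} if $\beta(t)(q,p)=(B(t)q,0)$ with $B(t)$ skew-symmetric and $B(i)V_i\subset V_i^\perp$. A \textbf{flat problem} is an equation
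\begin{equation}\label{eq:flat}
F(u):=g(t,u)\dot u+\sL u+\beta(t,u)u'+\sn(u)=0,\qquad u\in\cW^1_\loc,
\end{equation}
together with a closed bounded set $\cN\subset W$, subject to the following conditions.
\begin{itemize}
\item[\sc i.] $g$ and $\beta$ are smooth matrix functions on $I\times Y$, equal to $1$ and $0$ outside a compact set. The matrix $g$ is symmetric and positive definite, and $\beta(t,u(t))$ is magnetic for every $u\in W$.
\item[\sc ii.] $\sn:C^0(I;Y)\to E$ is smooth, and each of its derivatives is bounded on bounded sets.
\item[\sc iii.] On an open set $\cO\supset\cN$, the map $\sL u+\beta(t,u)u'+\sn(u)$ is the $L^2$-gradient of a function $\cA$.
\item[\sc iv.] Every solution with $u(s)\in\cN$ for all $s$ stays in the interior of $\cN$.
\end{itemize}
The problem is \textbf{Morse-Smale} if, for each solution $u$ in $\cN$, the formal adjoint $D_u^*$ of the linearization $D_u$ of $F$ has no kernel in $\cW$.
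\end{DEF}

\section{Flattening a polarized Floer problem}\label{sec:flat}

In this section we realize a stably polarizable $\cS$ as the solution set of a flat problem. All constructions are needed only near the compact set $\cK=\{(t,\gamma(t)):\gamma\in S\}\subset I\times M$, so we shrink $M$ freely.

\begin{DEF}\label{def:np}
A \emph{presentation} consists of an embedding $M\subset V$ in a Euclidean space, subspaces $V_i\supset L_i$, and a smooth family of retractions $\pi_t:U\to M$ of a neighborhood $U$ of $M$, such that $\pi_i$ maps $V_i$ into $L_i$ near the endpoints $\gamma(i)$, $\gamma\in S$. On $U\times V\subset Y$ consider the symplectic forms
\[ \Omega_t=\omega_0+\pi_t^*\omega. \]
They restrict to $\omega$ on $M=M\times\{0\}$, and $\Lambda_i$ is $\Omega_i$-Lagrangian near the endpoints. Let $\nu\to I\times M$ be the $\Omega_t$-orthogonal complement of $TM$ in $Y$. Since $TL_i\subset\Lambda_i$ is Lagrangian in $TM$, we have $\Lambda_i=TL_i\oplus\lambda_i$ along $L_i$, where $\lambda_i=\Lambda_i\cap\nu$ is Lagrangian in $\nu$. Thus $(\nu;\lambda_0,\lambda_1)$ pulls back to a triple over $S$. A \textbf{normal polarization} is a presentation together with a polarization of this triple.
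\end{DEF}

\begin{PROP}
If $\cS$ is stably polarizable, then it has a normal polarization.
\end{PROP}

\begin{proof}
Embed $M$ in a representation $V'$ by the Mostow-Palais theorem. Let $\varpi$ and $r_i$ be the nearest-point retractions onto $M$ and $L_i$. Let $e_i:V'\to V'$ be $v-r_i(v)$ times a cut-off function equal to $1$ near the endpoints $\gamma(i)$. Embed $M$ in $V=(V')^3$ by $v\mapsto(v,e_0(v),e_1(v))$. In coordinates $(v,w_0,w_1)$ put $V_i=\{w_i=0\}$ and
\[ \pi_t(v,w_0,w_1)=\varpi\big(v+(1-t)(w_0-e_0(v))+t(w_1-e_1(v))\big). \]
This is the identity on $M$, and $\pi_i=r_i(v)$ on $V_i$ near the endpoints. So we have a presentation.

Write $\pi_t^*\omega=\ip{B\cdot,\cdot}$. The shear $(a,b)\mapsto(a,b-\frac12Ba)$ carries $\Omega_t$ to $\omega_0$, and preserves $\Lambda_i$ at $t=i$. Applying $e^{\pi tJ_0/2}$ in the last two copies of $V'\times V'$ moves $\Lambda_0$ to $\Lambda_1$ through Lagrangians. Hence $\mathbf T\oplus\nu\cong V_\C$ as triples.

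Now suppose $\mathbf T\oplus R_\C\cong\ell_\C$. Since $S\times I$ is compact, there is a bundle $\ell'$ such that $\ell\oplus\ell'$ is a trivial bundle with fiber a representation $R'$. Then
\[ \nu\oplus R'_\C\cong\nu\oplus\mathbf T\oplus R_\C\oplus\ell'_\C\cong(V\oplus R\oplus\ell')_\C. \]
Adding $R'$ to $V$, $V_0$ and $V_1$ replaces $\nu$ by $\nu\oplus R'_\C$, which has a polarization.
\end{proof}

Fix a normal polarization $\ell$ and a compatible complex structure $j$ on $\nu$. Let $\sigma^\ell(\gamma,t)$ be the orthogonal reflection fixing $\ell$. It is symmetric and $j$-antilinear. We regard $S$ as a compact subset of $W$.

\begin{LEM}\label{lem:sigma}
There is a family $\sigma(u,t,x)$ of symmetric antilinear endomorphisms of $\nu_{t,x}$, smooth with bounded derivatives in $(u,t,x)\in E\times I\times M$, such that:
\begin{itemize}
\item[\sc i.] $|\sigma(\gamma,t,\gamma(t))-\sigma^\ell(\gamma,t)|<\frac12$ for $(\gamma,t)\in S\times I$;
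\item[\sc ii.] for $u$ near $S$ and $x\in L_i$, the map $\sigma(u,i,x)$ is the reflection fixing $\lambda_i$.
\end{itemize}
\end{LEM}

\begin{proof}
Choose a smooth section over $I\times M$ which satisfies {\sc ii}. Given $\gamma\in S$, correct it over $0<t<1$ so that it satisfies {\sc i} along the graph of $\gamma$. It then satisfies {\sc i} for all paths in a neighborhood of $\gamma$ in $S$. The topologies of $W$ and $E$ agree on the compact set $S$, so finitely many such sections can be patched by a partition of unity built from the functions $\|u-\gamma\|^2$. Finally average over $\Gamma$. Both operations preserve {\sc i} and {\sc ii}, which are convex conditions.
\end{proof}

A point $(t,y)$ near $\cK$ can be written uniquely as $y=x+\xi$, with $x\in M$ and $\xi\in\nu_{t,x}$ small. If $t=i$ and $y\in\Lambda_i$, then $x\in L_i$ and $\xi\in\lambda_i$. For $u=(q,p)=x+\xi$ in a small neighborhood $\cO$ of $S$ in $W$, and for a constant $c\ge1$, define
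\begin{equation}\label{eq:action}
\cA(u)=\cA_M\big(t\mapsto\pi_tq(t)\big)+\int_I\ip{p,\,q'-X_t(\pi_tq)}\,dt+c\,\cQ(u),
\end{equation}
where $\cQ(u)=\frac12\int_I\ip{\sigma(u,t,x)\xi,\xi}\,dt$ is formed with the metric of $\nu$. The functions $f_N$ of the Main Theorem will be restrictions of $\cA$ to finite-dimensional subspaces.

Since $p(i)\perp V_i$, integration by parts gives
\[ d\cA(u)\zeta=\int_I\big(\Omega_t(u',\zeta)-\vartheta_t(\zeta)\big)dt+c\,d\cQ(u)\zeta,\qquad
\vartheta_t=\omega(X_t-\partial_t\pi_t,\,d\pi_t\,\cdot)+d\ip{p,X_t\circ\pi_t}. \]
Define $\mathbf X_t$ by $\Omega_t(\mathbf X_t,\cdot)=\vartheta_t$. Along $M$ we have $\partial_t\pi_t=0$ and $\vartheta_t(a,b)=\omega(X_t,d\pi_ta)+\ip{b,X_t}$, so $\mathbf X_t=X_t$ there. Choose $\Omega_t$-compatible structures $\mathbf J_t$ equal to $J_t\oplus j$ along $M$, and let $g$ be the matrix of $\Omega_t(\cdot,\mathbf J_t\cdot)$. The negative gradient equation of $\cA$ is
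\begin{equation}\label{eq:stab}
\dot u+\mathbf J_t(u'-\mathbf X_t)+c\,g^{-1}\nabla\cQ(u)=0.
\end{equation}
Multiplied by $g$, this takes the form \eqref{eq:flat}, with $\beta$ the matrix of $\pi_t^*\omega$ and $\sn=-\vartheta_t+c\nabla\cQ$. We cut off $g-1$, $\beta$, $\vartheta$ and the integrand of $\cQ$ away from $\cK$. Then conditions {\sc i--iii} of Def.~\ref{def:flat} hold, after shrinking $\cO$. On maps into $M$ we have $\nabla\cQ=0$, and \eqref{eq:stab} is Floer's equation.

Choose a unitary connection $\nabla$ on $\nu$ which preserves $\lambda_i$ over $\{i\}\times L_i$. The following lemma is where the polarization is used.

\begin{LEM}\label{lem:normal}
For each $R$ there is a $c_0$ such that the following holds for $c\ge c_0$. Let $x:\R\times I\to M$ stay near $\cK$, with $x(s,i)\in L_i$. Let $\sigma$ be a field of symmetric antilinear endomorphisms of $\nu$ along $x$, with $|\sigma v|\ge\frac12|v|$, which is the reflection fixing $\lambda_i$ at $t=i$. Suppose $\|\dot x\|,\|x'\|,\|\nabla_s\sigma\|,\|\nabla_t\sigma\|\le R$ for all $s$. Let $\xi$ be a bounded section of $\nu$ along $x$ with $\xi(s,i)\in\lambda_i$, where $x,\xi\in\cW^1_\loc$. If
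\[ \|(\pm\nabla_s+j\nabla_t+c\sigma)\xi\|\le R\|\xi\|_\infty\quad\text{for all }s, \]
then $\xi=0$.
\end{LEM}

\begin{proof}
Let $\zeta=\chi_n\xi$ and $e=\|\nabla_t\zeta\|^2+c^2\|\zeta\|^2$. Then $\|\zeta\|_\infty^2\le\|\zeta\|^2+2\|\zeta\|\|\nabla_t\zeta\|\le2e/c$. Expand the integral of $|(\pm\nabla_s+j\nabla_t+c\sigma)\zeta|^2$ over the strip, and integrate the three cross terms by parts.

The term $\ip{\nabla_s\zeta,j\nabla_t\zeta}$ leaves a curvature term, bounded by $C\int\|\zeta\|_\infty^2\,ds$. Its boundary term vanishes because $\zeta$ and $\nabla_s\zeta$ lie in $\lambda_i$. Since $\sigma$ and $j\sigma$ are symmetric, the other two cross terms leave $c\ip{\zeta,(\nabla_s\sigma)\zeta}$ and $c\ip{\zeta,j(\nabla_t\sigma)\zeta}$, each bounded by $cR\int\|\zeta\|_\infty\|\zeta\|\,ds$. The boundary term $\ip{\zeta,j\sigma\zeta}$ vanishes because $\sigma\zeta=\zeta$ there. Therefore
\[ \Big(\frac14-\frac{C}{\sqrt c}\Big)\int e\,ds\le\int\|(\pm\nabla_s+j\nabla_t+c\sigma)\zeta\|^2ds\le\frac{4R^2}{c}\int e\,ds+2\int\dot\chi_n^2\|\xi\|^2ds, \]
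where $C$ depends only on $R$ and the geometry. For large $c$ this gives $\int e\,ds=O(1/n)$, so $\xi=0$.
\end{proof}

\begin{THM}[Flattening]\label{thm:flat}
Let $c$ be large, and let $\cN$ be the closed $\delta$-neighborhood of $S$ in $W$, for small $\delta\le1/c$. Then the solutions of \eqref{eq:stab} in $\cN$ are exactly the elements of $\cS$. In particular we obtain a flat problem. It is Morse-Smale if $\cS$ is.
\end{THM}

\begin{proof}
In this proof all constants are independent of $c$. Elements of $\cS$ are solutions. Conversely, let $u=x+\xi$ be a solution in $\cN$. Then $\|\xi\|_\infty\le C/c$ and $\|\nabla\cQ(u)\|\le C\|\xi\|$, so $\|u'\|$ and $\|\dot u\|$ are bounded by a constant.

Let $\kappa$ send a tangent vector at $x+\xi$ to its vertical part in $\nu_{t,x}$ with respect to $\nabla$. Along $M$ this is the projection onto $\nu$ along $TM$, which is $g$-orthogonal and complex linear. Hence
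\[ \kappa\dot u=\nabla_s\xi,\qquad \kappa u'=\nabla_t\xi+O(|\xi|),\qquad \kappa\mathbf J_t=j\kappa+O(|\xi|),\qquad \kappa\mathbf X_t=O(|\xi|). \]
Also $\kappa g^{-1}\nabla\cQ=\sigma\xi$ up to an error of $L^2$ norm $O(\|\xi\|_\infty^2)$; this error includes the term coming from the dependence of $\sigma$ on $u\in E$. Applying $\kappa$ to \eqref{eq:stab} gives
\begin{equation}\label{eq:normal}
\|(\nabla_s+j\nabla_t+c\sigma)\xi\|\le C\big(1+\|u'\|+c\|\xi\|_\infty\big)\|\xi\|_\infty\le R\|\xi\|_\infty .
\end{equation}
By Lem.~\ref{lem:sigma}, the other hypotheses of Lem.~\ref{lem:normal} hold when $\delta$ is small. So $\xi=0$, and $u$ solves Floer's equation in $M$. We have $\dot u\in H^1_\loc(\R\times I)$, so the equation gives $u\in W^{1,4}_\loc$, and $u$ is smooth by elliptic regularity. Since $\cS$ is isolated, $u\in\cS$.

Now let $\cS$ be Morse-Smale, let $u\in\cS$, and let $\eta\in\cW$ satisfy $D_u^*\eta=0$. Thus $\iint g(g^{-1}D_u\zeta,\eta)=0$ for all compactly supported $\zeta$. On sections $\zeta$ of $TM$, the operator $g^{-1}D_u$ is the linearized Floer operator of $M$. So the $TM$-component of $\eta$ is a bounded solution of the adjoint Floer equation, and vanishes. Hence $\eta$ is a section of $\nu$, with boundary values in $\lambda_i$. On sections of $\nu$, the computation leading to \eqref{eq:normal} gives
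\[ \kappa g^{-1}D_u=\nabla_s+j\nabla_t+c\sigma+\rho, \]
where $\rho$ is a field of endomorphisms. It is bounded independently of $c$ and $u$, because $\cS$ is $C^1$-bounded and the remaining terms involving $c$ are quadratic in $\xi$. Therefore $(-\nabla_s+j\nabla_t+c\sigma)\eta=-\rho^t\eta$, and $\eta=0$ by Lem.~\ref{lem:normal}.
\end{proof}

Since $\cS$ is compact in $C^\infty_\loc$, its topology agrees with the one induced from $\cW^1_\loc$.

\section{Galerkin approximations and their Conley indices}\label{sec:gal}

In this section we truncate an arbitrary flat problem. We write $\cS$ for its set of solutions in $\cN$, and $S=\{u(0):u\in\cS\}$.

Let $P_N$ be the spectral projection of $\sL$ for $[-N,N]$, with finite-dimensional image $E_N$. Let $\cT_N$ be the convex set of operators $T=\varphi(\sL)$, where $\varphi:\R\to[0,1]$ is even and equals $1$ on $[-N,N]$. Each such $T$ is symmetric, and has norm at most $1$ on both $E$ and $W$. It preserves the splitting into $q$ and $p$ components, because $\sL$ anticommutes with $(q,p)\mapsto(q,-p)$. Moreover
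\begin{equation}\label{eq:interp}
\|T\xi\|_\infty\le2[\xi],\qquad\text{where }[\xi]:=\|\xi\|_W^{1/2}\|\xi\|^{1/2}.
\end{equation}
If $T_n\in\cT_{N_n}$ and $N_n\to\infty$, then $T_n\to1$ strongly on $E$ and on $W$.

Suppressing $t$ from the notation, put $G_T(u)=Tg(Tu)T+1-T^2$ and
\begin{equation}\label{eq:FT}
F_T(u)=G_T(u)\dot u+\sL u+T\big(\beta(Tu)(Tu)'+\sn(Tu)\big).
\end{equation}
The operators $G_T(u)$ are uniformly positive. Where $Tu\in\cO$, the part of $F_T(u)$ not involving $\dot u$ is the gradient of $\cA(Tu)+\frac12\ip{\sL(1-T^2)u,u}$. Let $\cS_T$ be the set of $u\in\cW^1_\loc$ with $F_T(u)=0$ and $u(s)\in\cN$ for all $s$. Thus $\cS_1=\cS$.

The coefficients in \eqref{eq:FT} are smooth maps from $W$ to $E$ and to $\mathcal L(E)$, with derivatives bounded on bounded sets. Since $H^1(\Delta)$ is an algebra, $F_T:\cW^1(\Delta)\to\cE^1(\Delta)$ and $F_T:\cW\to\cE$ are smooth, with derivatives bounded on bounded sets uniformly in $T$. The linearization at $u$ is
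\[ D_{T,u}\xi=G_T(u)\dot\xi+dG_T(u)[\xi]\dot u+\mathsf H\xi, \]
where $\mathsf H$ is the derivative of the remaining terms of \eqref{eq:FT}. Define
\[ D^*_{T,u}\eta=-G_T(u)\dot\eta-dG_T(u)[\dot u]\eta+\big(dG_T(u)[\,\cdot\,]\dot u\big)^t\eta+\mathsf H\eta. \]
If $Tu(s)\in\cO$ for all $s$, then $\mathsf H$ is a Hessian, and $D^*_{T,u}$ is the formal adjoint of $D_{T,u}$.

\begin{DEF}
An operator $D=\pm G_s\partial_s+A_s$, with $A_s=\sL+T\beta_s\partial_tT+K_s$, is \textbf{admissible} with constant $C$ if:
\begin{itemize}
\item[\sc i.] $G_s$ is symmetric with $C^{-1}\le G_s\le C$, and $\beta_s$ is magnetic with $\|\beta_s\|_{H^1(I)}\le C$;
\item[\sc ii.] $\|G_s-G_r\|+\|\beta_s-\beta_r\|_\infty\le C|s-r|^{1/2}$;
\item[\sc iii.] $\|K_s\xi\|\le C[\xi]$.
\end{itemize}
It is \textbf{strongly admissible} if, in addition, $G$ and $A$ have norm at most $C$ in $H^1(\Delta;\mathcal L(E))$ and $H^1(\Delta;\mathcal L(W,E))$ for every interval $\Delta$ of length one.
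\end{DEF}

For fixed $T$ and fixed sign, both conditions are preserved by convex combinations. If $u$ is bounded in $W$ and $\dot u$ is bounded in $E$, then $D_{T,u}$ and $D^*_{T,u}$ are admissible, with a constant depending only on these bounds. Indeed, {\sc ii} follows from \eqref{eq:interp} applied to $u(s)-u(r)$. Each term of $K_s\xi$ is $T$ applied either to $d\sn(Tu)T\xi$, or to a pointwise product of a bounded coefficient, $T\xi$, and one of $T\dot u$, $(Tu)'$. So {\sc iii} also follows from \eqref{eq:interp}. Differentiating the same expressions in $s$ shows that both operators are strongly admissible when $u$ is bounded in $\cW$.

\begin{LEM}[Uniform ellipticity]\label{lem:ell}
Let $\Delta\subset\Delta^+$ be concentric intervals of lengths $1$ and $3$. Let $k=0$ if $D$ is admissible, or $k=1$ if $D$ is strongly admissible. Then for $\xi\in\cW^k(\Delta^+)$,
\[ \|\xi\|_{\cW^k(\Delta)}\le C'\big(\|D\xi\|_{\cE^k(\Delta^+)}+\|\xi\|_{\cE^0(\Delta^+)}\big), \]
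where $C'$ depends only on the admissibility constant, and not on $T$.
\end{LEM}

\begin{proof}
Freeze $G=G_r$ and $\beta=\beta_r$. For $\xi=(a,b)\in W$ we have
\[ (\sL+T\beta\partial_tT)\xi=\big(-b'+TB(Ta)',\ a'\big),\qquad \|(Ta)'\|\le\|a'\|. \]
This triangular form shows that $\|\xi'\|\le C\|(\sL+T\beta\partial_tT)\xi\|$. The operator $A^0=\sL+T(\beta\partial_t+\frac12\beta')T$ is symmetric on $W$, because $\beta$ is magnetic, and $\|T\beta'T\xi\|\le C[\xi]$. For $\xi$ compactly supported in $s$, the cross term $2\ip{\dot\xi,A^0\xi}=\partial_s\ip{\xi,A^0\xi}$ integrates to zero, so
\[ \int\|G^{-1/2}(\pm G\dot\xi+A^0\xi)\|^2ds=\int\big(\|G^{1/2}\dot\xi\|^2+\|G^{-1/2}A^0\xi\|^2\big)ds. \]
Using {\sc ii}, {\sc iii} and $[\xi]\le\epsilon\|\xi\|_W+\epsilon^{-1}\|\xi\|$, we obtain $\|\xi\|_{\cW^0}\le C(\|D\xi\|_{\cE^0}+\|\xi\|_{\cE^0})$ whenever $\xi$ is supported in a short interval about $r$, of a length depending only on the admissibility constant. Since $D(\chi\xi)=\chi D\xi\pm\dot\chi G\xi$, a partition of unity proves the case $k=0$, for any pair of nested intervals.

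For $k=1$, first let $\xi$ be compactly supported in $\Delta^+$. Apply the above to $\dot\xi$, using $D\dot\xi=\partial_s(D\xi)\mp\dot G\dot\xi-\dot A\xi$. The last two terms have $\cE^0$ norm at most
\[ C\big(\sup_s\|\dot\xi\|+\sup_s\|\xi\|_W\big)\le\epsilon\|\xi\|_{\cW^1}+C_\epsilon\|\xi\|_{\cW^0}, \]
and can be absorbed. For general $\xi$, cut off, and bound $\|\dot\chi G\xi\|_{\cE^1}$ by the case $k=0$.
\end{proof}

\begin{LEM}[Compactness]\label{lem:cpt}
The sets $\cS_T$ are bounded in $\cW$, uniformly in $T$. If $T_n\to T$ strongly and $u_n\in\cS_{T_n}$, then a subsequence of $u_n$ converges in $\cW^1_\loc$ to an element of $\cS_T$. The same holds if $(g,\beta,\sn)$ also vary along a smoothly convergent sequence.
\end{LEM}

\begin{proof}
For $u\in\cS_T$ the equation bounds $\|\dot u\|$, so $D_{T,u}$ is admissible. Since $D_{T,u}\dot u=0$, Lem.~\ref{lem:ell} with $k=0$ bounds $\dot u$ in $\cW^0(\Delta)$. This bounds $u$ in $\cW$.

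A subsequence of $u_n$ converges to some $u\in\cW$, weakly in $\cW^1_\loc$ and locally uniformly in $E$. By \eqref{eq:interp}, $T_nu_n\to Tu$ locally uniformly in $C^0(I;Y)$. The equation is linear in the derivatives of $u_n$, so we may pass to the weak limit, and $F_T(u)=0$. By strong convergence of $T_n$, it follows that $F_{T_n}(u)\to F_T(u)=0$ in $\cE^1_\loc$. Now
\[ \bar D_n(u_n-u)=-F_{T_n}(u),\qquad\text{where }\bar D_n=\int_0^1D_{T_n,\,u+\theta(u_n-u)}\,d\theta \]
is strongly admissible with a uniform constant. So $u_n\to u$ in $\cW^1_\loc$ by Lem.~\ref{lem:ell}, and $u(s)\in\cN$ because $\cN$ is closed. Varying coefficients do not affect the argument.
\end{proof}

\begin{COR}\label{cor:near}
The set $S$ is compact. For every $\epsilon>0$ there is an $N$ such that $u(s)$ and $Tu(s)$ are within $\epsilon$ of $S$ in $W$, for all $T\in\cT_N$, $u\in\cS_T$ and $s\in\R$.
\end{COR}

\begin{proof}
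Compactness is the case $T_n=1$ of Lem.~\ref{lem:cpt}. If the second claim failed, we could translate the offending values of $s$ to $0$ and apply Lem.~\ref{lem:cpt} with $T_n\to1$.
\end{proof}

From now on $N$ is so large that, for $T\in\cT_N$, all $u(s)$ and $Tu(s)$ as above stay a fixed distance away from the complement of $\cN$.

For $T=P_N$ the equation decouples. The component $v=(1-P_N)u$ is a bounded solution of $\dot v+\sL v=0$ on a subspace where $\sL$ has no kernel, so it vanishes. The component in $E_N$ follows the negative gradient flow of
\[ f_N=\cA|_{\cO\cap E_N},\qquad\text{for the metric }\int_I\ip{g(t,u)\,\cdot,\cdot}\,dt. \]
So $\cN\cap E_N$ is a compact isolating neighborhood for this flow, and evaluation at $s=0$ identifies $\cS_{P_N}$ with its maximal invariant set $S_N$.

We use the standard properties of the equivariant Conley index \cite{Conley,Fl87,Man}. It is the pointed $\Gamma$-homotopy type of the quotient of any invariant index pair. It is constant in a family of flows with a common isolating neighborhood, and it takes products of flows to smash products.

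\begin{DEF}
Let $I_N$ be the Conley index of $S_N$, and let $E_N^-\subset E_N$ be the sum of the negative eigenspaces of $\sL$. For the flat problem of Thm.~\ref{thm:flat}, the \textbf{Floer spectrum} is the genuine $\Gamma$-spectrum
\[ \SF(\cS)=\Sigma^{-E_N^-}\Sigma^\infty I_N. \]
\end{DEF}

A \emph{continuation} is a smooth family $(H^z,J^z)$, $z\in[0,1]$, with isolated sets $\cS^z$ having the following property: for each $z_0$ and each small neighborhood of $S^{z_0}$, the set $\cS^z$ consists of all trajectories in that neighborhood once $z$ is close to $z_0$. A normal polarization of it consists of one presentation and a polarization of $\nu$ over $\bigcup_z\{z\}\times S^z$. In Ex.~\ref{exp:iso}, any path of data of the type allowed there is a continuation, by Gromov-Floer compactness.

\begin{THM}\label{thm:sf}
Up to equivalence, $\SF(\cS)$ depends only on $\cS$ and its normal polarization, and is constant along normally polarized continuations. For each closed subgroup $\Gamma'\subset\Gamma$, the trajectories $\cS^{\Gamma'}$ in $M^{\Gamma'}$ inherit a normal polarization, and $\Phi^{\Gamma'}\SF(\cS)\simeq\SF(\cS^{\Gamma'})$.
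\end{THM}

\begin{proof}
Let $N<N'$. The operators $P_N+\tau(P_{N'}-P_N)$, $\tau\in[0,1]$, lie in $\cT_N$. They define flows on $E_{N'}$, with the common isolating neighborhood $\cN\cap E_{N'}$ by Cor.~\ref{cor:near}. At $\tau=0$ the flow is the product of the flow on $E_N$ and the linear flow of $-\sL$ on its complement. So $I_{N'}$ is the suspension of $I_N$ by $E_{N'}^-\ominus E_N^-$, which proves independence of $N$. Shrinking $\delta$ does not change $S_N$ for large $N$, again by Cor.~\ref{cor:near}.

Next consider a smooth family of flat problems, such that $\cN$ satisfies Def.~\ref{def:flat}-{\sc iv} at the parameter $z_0$. By the last sentence of Lem.~\ref{lem:cpt}, there is an $N_0$ such that $\cN\cap E_N$ is isolating for all $N\ge N_0$ and all $z$ near $z_0$. So the spectrum is locally constant in $z$.

This applies to the auxiliary choices $j,\sigma,\mathbf J$ and $c$. Any two are joined by a path, since the conditions on $\sigma$ are convex and the others range over contractible sets. The constant $R$ in \eqref{eq:normal} is uniform along the path, so Thm.~\ref{thm:flat} holds along it for all large $c$. The same argument applies to a continuation: near $z_0$ we can use the same $j,\sigma,c$ and $\cN$, because Lem.~\ref{lem:sigma}-{\sc i} is an open condition.

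Finally, take $\Gamma'$-fixed points in the presentation, the polarization and all the auxiliary choices. This gives data of the same kind for $\cS^{\Gamma'}$, and the resulting flow is the restriction of ours to $E_N^{\Gamma'}$. The fixed points of an invariant index pair form an index pair for the restricted flow. The claim follows from the formula $\Phi^{\Gamma'}\Sigma^{-R}\Sigma^\infty I_N\simeq\Sigma^{-R^{\Gamma'}}\Sigma^\infty I_N^{\Gamma'}$.
\end{proof}

\section{Structural stability of the Floer flow}\label{sec:conj}

In this section the flat problem is Morse-Smale, and we prove that truncation does not change its flow. We need right inverses of $D=D_{T,u}$ on bounded functions which are chosen canonically. We obtain them by inverting the case $\mu=0$ of the system
\[ \D^\mu_{T,u}:\cW\oplus\cW\to\cE\oplus\cE,\qquad \D^\mu_{T,u}(\xi,\eta)=(\xi-D^*\eta,\ D\xi+\mu\eta),\qquad\mu\in[0,1]. \]
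Write $\D=\D^0$. Let $u$ be bounded in $\cW$. Applying Lem.~\ref{lem:ell} to $D$ and $D^*$, first with $k=1$ and then with $k=0$, gives
\begin{equation}\label{eq:sys}
\|\zeta\|_{\cW^1(\Delta)}\le C\big(\|\D^\mu\zeta\|_{\cE^1(\Delta^{++})}+\|\zeta\|_{\cE^0(\Delta^{++})}\big),
\end{equation}
where $\Delta^{++}$ is the concentric interval of length $5$.

\begin{PROP}\label{prop:inv}
There are $N_0$ and $C$ such that $\D_{T,u}$ is invertible, with $\|\D_{T,u}^{-1}\|\le C$, for all $T\in\cT_{N_0}$ and $u\in\cS_T$.
\end{PROP}

\begin{proof}
We first prove that
\begin{equation}\label{eq:lower}
\|\zeta\|_\cW\le C\|\D_{T,u}\zeta\|_\cE .
\end{equation}
If not, there are $T_n\to1$, $u_n\in\cS_{T_n}$ and $\zeta_n$ with $\|\zeta_n\|_\cW=1$ and $\|\D_{T_n,u_n}\zeta_n\|_\cE\to0$. By \eqref{eq:sys}, after translating we may assume that $\|\zeta_n\|_{\cE^0([0,5])}$ is bounded away from zero. Pass to a subsequence along which $u_n\to u\in\cS$ in $\cW^1_\loc$, and $\zeta_n\to\zeta=(\xi,\eta)\in\cW\oplus\cW$ weakly in $\cW^1_\loc$ and strongly in $\cE^0_\loc$. Then $\zeta\ne0$. For a fixed compactly supported test function $\phi\in\cW$, we have $D_{T_n,u_n}\phi\to D_u\phi$ and $D^*_{T_n,u_n}\phi\to D^*_u\phi$ in $\cE^0(\R)$. Hence $\xi=D_u^*\eta$ and $D_u\xi=0$. It follows that
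\[ \int\chi_m^2\|\xi\|^2ds=\int\ip{D_u(\chi_m^2\xi),\eta}\,ds=2\int\chi_m\dot\chi_m\ip{g\xi,\eta}\,ds, \]
and so $\int\chi_m^2\|\xi\|^2ds\le C\int\dot\chi_m^2\|\eta\|^2ds=O(1/m)$. Thus $\xi=0$ and $D_u^*\eta=0$. The Morse-Smale condition gives $\eta=0$, a contradiction.

For surjectivity, fix $T$, $u$ and $\mu>0$. Form the same system out of $(1-\theta)(\partial_s+\sL)+\theta D$ and its formal adjoint, for $\theta\in[0,1]$, and regard it as an operator between the Hilbert spaces $\cW^1(\R)^2$ and $\cE^1(\R)^2$. For every $\theta$ we have
\[ \int\ip{\D^\mu\zeta,\zeta}\,ds=\int\big(\|\xi\|^2+\mu\|\eta\|^2\big)ds. \]
Together with \eqref{eq:sys}, squared and summed over unit intervals, this bounds the operator from below uniformly in $\theta$. At $\theta=0$ it is invertible: after Fourier transform in $s$, it acts on the $l$-eigenspace of $\sL$ by the matrix $\left(\begin{smallmatrix}1&ik-l\\ ik+l&\mu\end{smallmatrix}\right)$, of determinant $\mu+k^2+l^2$. By the method of continuity it is invertible at $\theta=1$.

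Given $f\in\cE\oplus\cE$, we can therefore solve $\D^{1/n}\zeta_n=\chi_nf$ with $\zeta_n\in\cW^1(\R)^2$. By \eqref{eq:lower}, $\|\zeta_n\|_\cW\le C\|f\|_\cE+Cn^{-1}\|\zeta_n\|_\cW$, so the $\zeta_n$ are bounded in $\cW$. A local weak limit solves $\D\zeta=f$.
\end{proof}

\begin{THM}[Conjugacy]\label{thm:conj}
For large $N$, the critical points of $f_N$ in $S_N$ are non-degenerate, and their stable and unstable manifolds meet transversely along $S_N$. There is a homeomorphism $h:\cS\to S_N$ which conjugates translation to the negative gradient flow of $f_N$.
\end{THM}

\begin{proof}
Fix $N\ge N_0$. A bounded $E_N$-valued solution $\eta$ of the adjoint linearized equation along an orbit $u$ in $S_N$ gives an element $(0,\eta)$ of $\ker\D_{P_N,u}$, so it vanishes. For constant orbits this says that the Hessian of $f_N$ is non-degenerate. For the other orbits it is the usual criterion for transversality.

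\emph{Construction of $h$.} Put $T_\tau=1-\tau(1-P_N)\in\cT_N$ for $\tau\in[0,1]$, and write $F_\tau$, $D_{\tau,u}$, $\D_{\tau,u}$ for the corresponding maps and operators. They are smooth in $(\tau,u)\in[0,1]\times\cW$, with derivatives bounded on bounded sets. The set
\[ \mathcal Z=\{(\tau,u):u\in\cS_{T_\tau}\}\subset[0,1]\times\cW \]
is closed, and it is bounded by Lem.~\ref{lem:cpt}. By Prop.~\ref{prop:inv}, $\D_{\tau,u}$ has a uniformly bounded inverse on the $\epsilon$-neighborhood of $\mathcal Z$, for some $\epsilon>0$. On this neighborhood put
\[ \zeta(\tau,u)=-\D_{\tau,u}^{-1}\big(0,\ \partial_\tau F_\tau(u)\big), \]
and let $\mathcal X(\tau,u)\in\cW$ be its first component. The vector field $\mathcal X$ is smooth and bounded, has bounded derivative, and commutes with translations. It satisfies $D_{\tau,u}\mathcal X=-\partial_\tau F_\tau(u)$. Hence $F_\tau(u_\tau)$ is constant along solutions of the ordinary differential equation
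\begin{equation}\label{eq:moser}
\frac{du_\tau}{d\tau}=\mathcal X(\tau,u_\tau)\qquad\text{in the Banach space }\cW.
\end{equation}

A solution which starts in $\mathcal Z$ remains in $\mathcal Z$. Indeed, $F_\tau(u_\tau)=0$ persists, and the condition that $u_\tau(s)\in\cN$ for all $s$ is closed in $\tau$. It is also open, because elements of $\cS_{T_\tau}$ stay a fixed distance from the complement of $\cN$, and $\cW$ embeds in the bounded continuous functions $\R\to W$. The existence time for initial values in $\mathcal Z$ is uniform, so these solutions exist for all $\tau\in[0,1]$, both forwards and backwards. Flowing from $\tau=0$ to $\tau=1$ therefore gives a bijection $h:\cS\to\cS_{P_N}=S_N$. By uniqueness of solutions, it commutes with translations.

\emph{Continuity of $h$.} The norm topology of $\cW$ does not see the breaking of trajectories, so we must prove continuity in $\cW^1_\loc$. Let $w(s)=\exp(-a\sqrt{1+s^2})$, with $a>0$ small. The commutator $[\D,w]$ is of order zero and has $\|[\D,w]\zeta\|_\cE\le Ca\|w\zeta\|_\cW$. Applying \eqref{eq:lower} to $w\zeta$ gives, on $\mathcal Z$,
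\[ \|w\zeta\|_\cW\le C\|w\D\zeta\|_\cE . \]
For $(\tau,u),(\tau,v)\in\mathcal Z$ we have
\[ \D_{\tau,u}\big(\zeta(\tau,u)-\zeta(\tau,v)\big)=\big(0,\ \partial_\tau F_\tau(v)-\partial_\tau F_\tau(u)\big)+(\D_{\tau,v}-\D_{\tau,u})\zeta(\tau,v). \]
The maps $F_\tau$ and $\D_{\tau,u}$ are local in $s$, and $\zeta(\tau,v)$ is bounded in $\cW$. So on each unit interval $\Delta$, the right side has $\cE^1(\Delta)$ norm at most $C\|u-v\|_{\cW^1(\Delta)}$. Consequently
\[ \|w(\mathcal X(\tau,u)-\mathcal X(\tau,v))\|_\cW\le C\|w(u-v)\|_\cW . \]
By Gr\"onwall's inequality, $h$ and $h^{-1}$ are Lipschitz for the metric $\|w(u-v)\|_\cW$. On bounded subsets of $\cW$ this metric induces the topology of $\cW^1_\loc$. So $h$ is a homeomorphism.
\end{proof}

\begin{COR}\label{cor:cat}
If $\cS$ is a stably polarizable Morse-Smale isolated set of Floer trajectories, then $\cF(\cS)$ is isomorphic, as a topological category, to the flow category of $f_N$ on $S_N$ for all large $N$.
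\end{COR}

\begin{proof}
Combine Thms.~\ref{thm:flat} and \ref{thm:conj}. A conjugacy preserves rest points, broken orbits, concatenation and the Hausdorff topology.
\end{proof}

\section{The CJS construction, and recovering the Conley index}\label{sec:cjs}

In this section we deduce part {\sc ii} of the Main Theorem. We use smooth flow categories, stable normal framings and the stable CJS construction in the sense of \cite[Defs.~2.9, 2.16, 5.4]{Bon}. A vector field $v$ is \emph{gradient-like} for a Morse function $F$ if $vF<0$ away from the critical points, and $v$ is a negative gradient of $F$ near them. We need three known results.
\begin{itemize}
\item[\sc i.] (Conley-Easton \cite{CE}.) An isolated invariant set of a smooth flow has arbitrarily small \emph{isolating blocks}. These are compact isolating neighborhoods $B$ with smooth boundary $\partial^{\rm in}\cup\partial^{\rm out}$, such that the flow enters transversely through the interior of $\partial^{\rm in}$, leaves transversely through the interior of $\partial^{\rm out}$, and is externally tangent along their common boundary.
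\item[\sc ii.] (Qin \cite[Thm.~4.1]{Qin}.) A Morse-Smale gradient-like field for $F$ on a closed manifold is topologically conjugate, by a homeomorphism fixing the critical points, to a Morse-Smale gradient-like field for $F$ which equals $(x_-,-x_+)$ in Morse charts.
\item[\sc iii.] (Bonciocat \cite[Thm.~3.7, Cor.~4.4, Thm.~5.9]{Bon}.) For a field of the latter kind on a closed manifold $\hat M$, the flow category has smooth corner structures and a stable normal framing, whose CJS construction is $\Sigma^\infty_+\hat M$. As shown in the proof of that Thm.~5.9, the equivalence respects the filtrations by critical value, and is an equivalence on each graded quotient.
\end{itemize}

\begin{LEM}\label{lem:window}
Let $S$ be a Morse-Smale isolated invariant set of the negative gradient flow of a function $f$ on a finite-dimensional manifold. There are a closed manifold $\hat M$, a Morse function $F$ with a Morse-Smale gradient-like field, and regular values $\pm r$, such that the maximal invariant set of $F^{-1}[-r,r]$ has a neighborhood on which the flow is identified with the given flow near $S$.
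\end{LEM}

\begin{proof}
Take an isolating block $B$. The points of $\partial^{\rm in}$ whose forward orbits stay in $B$ form a compact subset of the interior of $\partial^{\rm in}$. Let $A$ be a compact neighborhood of this subset with smooth boundary, also in the interior of $\partial^{\rm in}$. Remove from $B$ the orbit segments starting in $\partial^{\rm in}\setminus A$. What remains is a compact manifold with corners, whose side $\partial A\times[0,1]$ consists of orbit segments. Rescale the field near the side so that these segments take unit time, and glue on $A\times[0,1]$ with its product flow. We obtain a compact cobordism $Z$, with a field $v$ which enters transversely through the top, leaves transversely through the bottom, and has maximal invariant set $S$. The top is the double of $A$.

Let $\tau^+,\tau^-:Z\to[0,\infty]$ be the time since entering $Z$ and the time until leaving it. They are continuous, smooth where finite, and both infinite exactly on $S$. Let $\chi$ be a cut-off function supported near $S$ and equal to $1$ on an open neighborhood $O$ of $S$. On the compact set $Z\setminus O$ we have $\min(\tau^+,\tau^-)\le\tau_0$ for some $\tau_0>0$. Choose a smooth non-increasing $\psi$ with $\psi(0)=1$, with $\psi'<0$ on $[0,\tau_0]$, and with $\psi=0$ on $[\tau_0+1,\infty]$. Put
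\[ F=\psi(\tau^+)-\psi(\tau^-)+\epsilon\chi f. \]
The derivative of the first two terms along $v$ is $\psi'(\tau^+)+\psi'(\tau^-)$. It is non-positive everywhere and negative on $Z\setminus O$. Also, $F=\epsilon f$ near $S$. So for small $\epsilon>0$ the function $F$ is Morse and $v$ is gradient-like.

On the top and the bottom, $F$ is independent of $\epsilon$, and is positive and negative respectively. Choose $r>0$ with $|F|>r$ on $\partial Z$, and then shrink $\epsilon$ so that $|F|<r$ on $S$. The flow identifies $F^{-1}(r)$ with the top, which is a double and hence a boundary. The level $F^{-1}(-r)$ is cobordant to it, so is also a boundary. Cap off both ends of $F^{-1}[-r,r]$ to form $\hat M$, and extend $F$ and $v$ with $|F|>r$ in the interiors of the caps. Transversality holds between the critical points in $S$. The remaining transversality conditions are achieved by Smale's perturbation \cite{Smale}, performed just above each critical point of the lower cap and then just below each critical point of the upper cap.
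\end{proof}

\begin{THM}[CJS equals Conley]\label{thm:cjs}
Let $\cS$ be a Morse-Smale isolated set of Floer trajectories with a normal polarization. Then $\cF(\cS)$ is the underlying topological category of a smooth graded flow category with a stable normal framing, for which
\[ {\rm CJS}(\cF(\cS))\simeq\SF(\cS). \]
In particular, $H_*(\SF(\cS);\mathbb Z/2)$ is the Floer homology of $\cS$, and $H_*(\SF(\cS);\mathbb Z)$ is its Floer homology for the coherent orientations given by the framing.
\end{THM}

\begin{proof}
Apply Lem.~\ref{lem:window} to $S_N$. The pair $(F^{-1}[-r,r],F^{-1}(-r))$ is an index pair for $S_N$, so
\[ I_N\simeq F^{-1}(-\infty,r]\,/\,F^{-1}(-\infty,-r]. \]
Replace the field by the one from result {\sc ii}; this changes neither $F$ nor the topological flow category. By Cor.~\ref{cor:cat}, $\cF(\cS)$ is isomorphic to the full subcategory of the flow category of $\hat M$ on the critical points with values in $[-r,r]$. A broken trajectory between two such points breaks only at such points. So this subcategory inherits the corner structures and the stable normal framing of result {\sc iii}.

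By definition, its CJS construction is the subquotient of the CJS construction of $\hat M$ corresponding to $[-r,r]$. By result {\sc iii} and the five lemma, this subquotient is $\Sigma^\infty I_N$ when the objects are graded by the Morse index. Grading them instead by the Morse index minus $\dim E_N^-$ gives $\SF(\cS)$. Finally, by \cite[Prop.~5.8]{Bon} the cellular complex of the CJS construction counts the zero-dimensional moduli spaces of $\cF(\cS)$, so it is the Floer complex.
\end{proof}

\end{document}
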